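\documentclass[reqno, 12pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1.1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newcommand \R {\mathbb{R}}
\newcommand \C {\mathbb{C}}
\newcommand \Oh {\mathcal{O}}
\newcommand \D {\partial}
\newcommand \eps {\varepsilon}
\newcommand \X {\mathcal{X}}
\newcommand \K {\mathcal{K}}
\newcommand \T {\mathcal{T}}
\newcommand \I {\mathcal{I}}
\newcommand \area {\mathsf{a}}

\DeclareMathOperator \im {Im}
\DeclareMathOperator \re {Re}
\DeclareMathOperator \Tr {Tr}
\DeclareMathOperator \supp {supp}
\DeclareMathOperator \dist {dist}

\newtheorem{lem}{Lemma}
\newtheorem*{thm}{Theorem}
\numberwithin{equation}{section}
\numberwithin{lem}{section}

\title{Resonant uniqueness of generic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n \ge 2$, the resonances of the single operator $-\Delta+V$ determine a Baire generic smooth compactly supported potential $V$, up to isometry, among all bounded real potentials of compact support.
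\end{abstract}

\maketitle

\section{Introduction}

Do the resonances of $-\Delta+V$ on $\R^n$ determine the potential $V$, up to an isometry of $\R^n$? For nonzero potentials in more than one dimension, positive answers have relied on symmetry and on the extra data supplied by a semiclassical parameter. Datchev-Hezari \cite{dh} show that in odd dimensions a radial monotonic potential is determined by the resonances of $-h^2\Delta+V$ along a sequence $h \to 0$. Symmetry plays a similar role in the semiclassical problem for eigenvalues (see \cite{gu,dhv}, and \cite{wang,wei} for recent results which need only one symmetry).

Here we work with one operator and with no symmetry. Fix a nonempty bounded connected open set $\Omega \subset \R^n$, and let
\[
\X = \textrm{the closure of } C_c^\infty(\Omega;\R) \textrm{ in } C^\infty(\R^n).
\]
If $\Omega$ is a ball, this is the Fr\'echet space of all smooth real potentials supported in $\overline\Omega$. The resolvent $(-\Delta+V-\lambda^2)^{-1}\colon L^2_{\textrm{comp}} \to L^2_{\textrm{loc}}$ continues meromorphically from $\im \lambda>0$ to $\C$ if $n$ is odd, and to the logarithmic cover of $\C\setminus 0$ if $n$ is even. Its poles, counted with multiplicity and including those which come from eigenvalues, are the \textit{resonances}. For $n$ even we follow \cite{chr} and call $0$ a resonance if the cutoff resolvent has no limit as $\lambda \to 0$ along $i(0,\infty)$.

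Our result is that the answer to the question is generically yes.

\begin{thm}
Let $n \ge 2$. There is a dense $G_\delta$ set $\mathcal G \subset \X$ with the following property. If $V \in \mathcal G$, if $W \in L^\infty(\R^n;\R)$ has compact support, and if $-\Delta+V$ and $-\Delta+W$ have the same resonances, then $V = W \circ g$ for an isometry $g$ of $\R^n$.
\end{thm}

The potential $W$ need not be generic, close to $V$, or supported in $\Omega$. By scaling, the same statement holds for $-h^2\Delta+V$ with any one value of $h$. Our argument uses exact equality of the resonances, and it does not decide whether a given potential belongs to $\mathcal G$.

For a single operator with $n \ge 2$, the closest results in the literature are rigidity and compactness theorems. The zero potential is determined by its resonances, by work of S\'a Barreto-Zworski \cite{sbz}, Smith-Zworski \cite{sz} and Christiansen \cite{chr}. The last two papers also show that the resonances determine Sobolev regularity. Isoresonant smooth potentials supported in a fixed ball form a compact set when $n \le 3$ (Hislop-Wolf \cite{hw} and Christiansen \cite{chr}). On the line, Zworski \cite{z01} treats even potentials, and Korotyaev \cite{kor} describes the isoresonant sets, which are in general nontrivial. There are also complex potentials with no resonances at all \cite{chr06}. For obstacles, Hassell-Zworski \cite{hz} prove that the ball in $\R^3$ is determined.

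The proof starts from the expansion of the heat trace in powers of the potential, in a form close to that of Ba\~nuelos-S\'a Barreto \cite{bs}. For real Schwartz $V$ and $z>0$,
\begin{equation}\label{e:heat}
\begin{split}
\Tr (e^{z(\Delta-V)} - e^{z\Delta}) &= (4\pi z)^{-n/2}\Big(-z\int V dx + z^2 Z_V(z)\Big), \\
Z_V(z) &= \sum_{m \ge 2} \frac 1{m!} T_m(s \mapsto e^{-zs};V,\dots,V).
\end{split}
\end{equation}
Here $T_m$ is the symmetric multilinear form
\begin{equation}\label{e:tm}
T_m(G;U_1,\dots,U_m) = \int_{\Gamma_m}\int_{[0,1]^m} G^{(m-2)}(v(\xi,\tau))\, \hat U_1(\xi_1)\cdots \hat U_m(\xi_m)\, d\tau d\xi .
\end{equation}
We normalize $U(x) = \int e^{ix\cdot\xi}\hat U(\xi)d\xi$, and give $\Gamma_m = \{\xi_1+\dots+\xi_m=0\}$ the measure $(2\pi)^n d\xi_1\cdots d\xi_{m-1}$. The function $v$ is the variance
\[
v(\xi,\tau) = \int_0^1 |P(t)|^2dt - \Big|\int_0^1 P(t)dt\Big|^2, \qquad P(t) = \sum_{j \colon \tau_j \le t}\xi_j .
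\]
In \S\ref{s:trace} we derive \eqref{e:heat}, and deduce from known results that the resonances generically determine $Z_V$.

The Taylor coefficients of $Z_V$ at $0$ are the usual heat invariants. We use information which lies beyond all of them. To a given $V_0$ we add finitely many very small wave packets with frequencies near a large number $N$, and we show that any $W$ with the same $Z$ must contain similar packets in the same configuration. In \S\ref{s:inv} we recover a quadratic and a cubic invariant of each packet. The cubic one involves the circumradius of an acute triangle of frequencies, and this is why we need $n \ge 2$. The packets are extremizers of a sharp inequality between the two invariants (\S\ref{s:sharp}), which takes the place of the isoperimetric inequality in \cite{dh,dhv,hz}. This forces each packet of $W$ to concentrate at one point. The sharp constant detects the value of $W$ at that point, and further cubic invariants detect the distances between the points (\S\ref{s:rec}). Baire's theorem turns this approximate statement into an exact one (\S\ref{s:proof}).

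Since only $Z_V$ is used, the proof gives the same conclusion for every real Schwartz $W$ which has the same relative heat trace, or equivalently the same spectral shift function, as $V \in \mathcal G$.

\section{Proof of the theorem}\label{s:proof}

We write $\|\cdot\|$ for the $L^2$ norm, and list the argument of a multilinear form only once when all its arguments agree. By the Cauchy-Schwarz inequality,
\begin{equation}\label{e:basic}
|T_m(G;U_1,\dots,U_m)| \le \sup_{s \ge 0}|G^{(m-2)}(s)|\ \|U_1\|\,\|U_2\| \prod_{j\ge 3}\|\hat U_j\|_{L^1}.
\end{equation}
Hence the series in \eqref{e:heat} defines $Z_V(z)$ for all $V \in H^n(\R^n)$ and $\re z \ge 0$. It is continuous in $(V,z)$ and holomorphic in $\re z>0$, and $Z_V(0) = \|V\|^2/2$ for real $V$. For $A>0$ let
\[
\K_A = \{W \textrm{ real} \colon \|\langle x\rangle W\|_{H^{3n}} \le A\}.
\]
This set is compact in $H^n$, and both $\sup \langle x \rangle|W|$ and $\int\langle\xi\rangle^{2n}|\hat W|d\xi$ are bounded on it.

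Given $V_0 \in C_c^\infty(\Omega;\R)$, we consider distinct points $X_i \in \Omega$ of two kinds. A \textit{probe} is any point, together with a sign $\sigma_i = \pm1$. An \textit{anchor} is a point outside $\supp V_0$. A pair $(i,j)$, $i \ne j$, is \textit{linked} if $X_j$ is an anchor and $|X_i-X_j| < \dist(X_i,\D\Omega)$. The following lemma is proved in \S\S\ref{s:inv}--\ref{s:rec}.

\begin{lem}\label{l:key}
Fix $V_0 \in C_c^\infty(\Omega;\R)$, finitely many probes and anchors, numbers $A,\gamma>0$, and an integer $K \ge 1000n$. There are $V_N \in C_c^\infty(\Omega;\R)$, with $V_N \to V_0$ in $C^{K-3}$ as $N \to \infty$, such that the following holds for all large $N$. If $W \in \K_A$ and $Z_W = Z_{V_N}$, then there are points $Y_i \in \R^n$ with
\begin{align}
\sigma_i(W(Y_i) - V_0(X_i)) &\ge -\gamma \quad \textrm{for every probe},\label{e:val}\\
\big||Y_i-Y_j| - |X_i-X_j|\big| &\le \gamma \quad \textrm{for every linked pair}.\label{e:dis}
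\end{align}
\end{lem}

Let $\mathsf d(V,W) = \inf_g\|V - W\circ g\|$, the infimum being over isometries. If $\mathsf d(V,W)=0$ then $V = W \circ g$ for some $g$, because for $V \ne 0$ a minimizing sequence of isometries is bounded. For each positive integer $A$ put
\[
\mathcal B_A = \{V \in \X\colon \textrm{there is } W \in \K_A \textrm{ with } Z_W = Z_V \textrm{ and } \mathsf d(V,W) \ge 1/A\}.
\]
This set is closed since $\K_A$ is compact. We claim that its interior is empty.

If not, there are $V_0 \in C_c^\infty(\Omega;\R)$, $V_0 \ne 0$, and $K \ge 1000n$ such that $\mathcal B_A$ contains every element of $\X$ close enough to $V_0$ in $C^{K-3}$. Choose distinct points $X_1,X_2,\dots$ so that the probes of each sign are dense in $\Omega$ and the anchors are dense in $\Omega\setminus\supp V_0$. Apply Lemma \ref{l:key} to the first $k$ points, with $\gamma = 1/k$ and with $N$ so large that $V_N$ lies in $\mathcal B_A$ and is within $1/k$ of $V_0$ in $C^{K-3}$. Let $W_k \in \K_A$ be given by the definition of $\mathcal B_A$, and let $Y_{i,k}$ be the corresponding points. Along a subsequence $W_k \to W$ in $H^n$, hence uniformly, and
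\begin{equation}\label{e:contra}
\|W\| = \|V_0\|, \qquad \mathsf d(V_0,W) \ge 1/A.
\end{equation}

For $x \in \Omega$, the open ball with center $x$ and radius $\dist(x,\D\Omega)$ is not contained in $\supp V_0$. So there are open balls $B \ni x$ and $B' \subset \Omega\setminus\supp V_0$ such that every probe in $B$ is linked to every anchor in $B'$, and any two anchors in $B'$ are linked. As $\Omega$ is connected, any two probes are joined by a chain of linked pairs. Also, each anchor is linked to some probe. If $X_i$ is a probe with $\sigma_iV_0(X_i)>0$, then $Y_{i,k}$ is bounded in $k$ by \eqref{e:val} and the uniform decay of $W_k$. By \eqref{e:dis} the same is true for every $i$, and we may assume $Y_{i,k} \to Y_i$ for every $i$. The limits satisfy \eqref{e:val} and \eqref{e:dis} with $\gamma=0$.

The map $X_i \mapsto Y_i$ preserves distances between the anchors in $B'$, so it agrees on them with an isometry $g$. A point is determined by its distances to a dense subset of a ball, so $Y_i = g(X_i)$ for the probes in $B$ as well. Overlapping balls $B$ give the same $g$, and hence one $g$ serves for all probes. Now \eqref{e:val}, used with both signs, gives $W\circ g = V_0$ on $\Omega$. Since $\|W\|=\|V_0\|$, this holds on all of $\R^n$, contradicting \eqref{e:contra}.

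If $n \ge 3$, let $\mathcal B_0$ be the set of $V \in \X$ for which $I + V(-\Delta)^{-1}$ is not invertible on $L^2(\Omega)$. It is closed. Its interior is empty because, by compactness of $V(-\Delta)^{-1}$, the set $\{t \colon tV \in \mathcal B_0\}$ is discrete. For $V \notin \mathcal B_0$ the resolvent identity shows that $0$ is not a resonance. If $n=2$, let $\mathcal B_0$ be empty. By Baire's theorem
\[
\mathcal G = \X \setminus \bigcup_{A=0}^\infty \mathcal B_A
\]
is a dense $G_\delta$ set. If $V$ and $W$ are as in the theorem, then by Lemma \ref{l:res} below $W$ is smooth and $Z_W=Z_V$. Thus $W \in \K_A$ for all large $A$, and so $\mathsf d(V,W)=0$. \qed

\section{The quadratic and cubic invariants}\label{s:inv}

The values of the step function $P$ are the vertices of a closed polygon of length $\sum|\xi_j|$. Such a polygon lies in a ball of radius $\sum|\xi_j|/4$, centered midway between two points which bisect it. Moreover no side is longer than the sum of the others. Hence, on $\Gamma_m$,
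\begin{equation}\label{e:poly}
\sqrt{v(\xi,\tau)} \le \frac14\sum_j|\xi_j|, \qquad\textrm{and}\qquad |\xi_j| \ge \frac{\sqrt{v(\xi,\tau)}}m \textrm{ for at least two } j.
\end{equation}
We first pass from exponentials to general test functions, and compare the high frequency tails $e_U(\lambda) = \|1_{\{|D| \ge \lambda\}}U\|$. The comparison is a frequency-localized version of the a priori estimates in \cite{bru,hw}.

\begin{lem}\label{l:test}
Let $V,W \in H^n$ be real, with $Z_V=Z_W$, and let $M \ge 1$ be an integer. There is $C$, depending only on $n$, $M$ and a bound for the two $H^n$ norms, such that
\begin{equation}\label{e:test}
\Big|\sum_{m=2}^{M+1}\frac1{m!}\big(T_m(G;V) - T_m(G;W)\big)\Big| \le C\|G^{(M)}\|_{L^\infty}
\end{equation}
whenever $G \in C^\infty(\R)$ is bounded with all its derivatives, and
\begin{equation}\label{e:tail}
e_W(\lambda) \le C\big(e_V(\lambda/C) + \lambda^{-M}\big), \qquad \lambda \ge 1.
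\end{equation}
\end{lem}

\begin{proof}
Let $\varphi$ be a Schwartz function with integral $1$, with all higher moments zero, and with $\supp\hat\varphi \subset [-1,1]$. If $G$ has compact support, then $G*\varphi$ is a superposition of the functions $e^{-its}$, $|t| \le 1$. Integrating $Z_V(it) = Z_W(it)$ gives
\[
\sum_{m \ge 2}\frac1{m!}\big(T_m(G*\varphi;V) - T_m(G*\varphi;W)\big) = 0.
\]
By Bernstein's inequality $\|(G*\varphi)^{(j)}\|_{L^\infty} \le \|\varphi\|_{L^1}\|G^{(i)}\|_{L^\infty}$ for all $j \ge i$. With $i=0$, this lets us remove the support assumption by truncation and dominated convergence. With $i=M$ and \eqref{e:basic}, it bounds the sum over $m \ge M+2$ by the right side of \eqref{e:test}. For $j<M$ Taylor's formula gives $\|(G-G*\varphi)^{(j)}\|_{L^\infty} \le C\|G^{(M)}\|_{L^\infty}$, and \eqref{e:test} follows.

Now take $G(s) = G_0(s/\lambda^2)$, where $0 \le G_0 \le 1$, $G_0=0$ on $(-\infty,1]$ and $G_0=1$ on $[2,\infty)$. Then
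\[
T_2(G;W) = (2\pi)^n\int|\hat W(\xi)|^2\int_0^1 G(\alpha(1-\alpha)|\xi|^2)\,d\alpha d\xi \ge \tfrac12 e_W(4\lambda)^2.
\]
By \eqref{e:basic} and \eqref{e:poly}, $|T_m(G;U)| \le C\lambda^{-2(m-2)}e_U(\lambda/m)^2$ for $U=V,W$. So \eqref{e:test} gives
\[
e_W(4\lambda) \le C\big(e_V(\lambda/(M+1)) + \lambda^{-1}e_W(\lambda/(M+1)) + \lambda^{-M}\big).
\]
Substituting this into itself $M$ times proves \eqref{e:tail} for large $\lambda$. For bounded $\lambda$ it is trivial.
\end{proof}

Next we compute the multiplier in \eqref{e:tm} when all but $d$ of the frequencies are small, for $d = 2,3$. Fix $0<\kappa\le 1/100$ and let
\[
\T = \{\xi \in \Gamma_3\colon ||\xi_j|-1| \le \kappa,\ j=1,2,3\}.
\]
For $\xi \in \T$ let $\rho(\xi)$ and $\area(\xi)$ be the circumradius and the area of the triangle with sides $\xi_j$. The triangle is acute, so the law of sines gives
\begin{equation}\label{e:rho}
\min|\xi_j| \le \sqrt3\,\rho(\xi) \le \max|\xi_j|.
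\end{equation}
For $\xi \in \Gamma_2$ put $\rho(\xi) = |\xi_1|/2$ and $\area(\xi) = |\xi_1|$. For $G$ vanishing on $(-\infty,0]$ define
\[
\I_dG(s) = \int_{\R^{d-1}}G^{(d-2)}(s-|u|^2)\,du.
\]
Then $\I_3G = \pi G$. Every $\Phi \in C_c^\infty((0,\infty))$ equals $\I_2G$ with $G = \pi^{-1}\I_2\Phi'$. This $G$ vanishes to the left of $\supp\Phi$, and $\|G^{(j)}\|_{L^\infty} \le C\|\Phi^{(j+1)}\|_{L^\infty}$ with $C$ depending only on the diameter of $\supp\Phi$.

For $\xi \in \Gamma_d$ and $\zeta \in (\R^n)^l$, let $m_{d,l}(\xi,\zeta)$ be the value of $\int G^{(d+l-2)}(v)d\tau$ at the frequencies $(\xi_1,\dots,\xi_{d-1},\xi_d - \sum\zeta_i,\zeta_1,\dots,\zeta_l)$.

\begin{lem}\label{l:mult}
Let $G\in C^\infty(\R)$ vanish on $(-\infty,c]$, where $c>0$ if $d=2$ and $c = 0.29$ if $d=3$, and put $\Phi = \I_dG$. Let $\xi$ range over a compact subset of $\Gamma_2\setminus0$ if $d=2$, and over $\T$ if $d=3$. Then for $|\zeta|$ small
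\[
m_{d,l}(\xi,\zeta) = \sum_{j=0}^l\int a_{j,\omega}(\xi,\zeta)\,\Phi^{(j)}(s_\omega(\xi,\zeta))\,d\omega, \qquad m_{d,l}(\xi,0) = \frac{\Phi^{(l)}(\rho(\xi)^2)}{\area(\xi)}.
\]
Here $d\omega$ is a finite measure, the functions $a_{j,\omega}$ and $s_\omega$ are independent of $G$ and smooth uniformly in $\omega$, and $s_\omega(\xi,0) = \rho(\xi)^2$.
\end{lem}

Note that if $|\xi_1| \le \sqrt c$ and $\zeta$ is small, then $m_{2,l}=0$ by \eqref{e:poly}.

\begin{proof}
The variance is unchanged if all the times $\tau_j$ are rotated in $\R/\mathbb Z$. The first $d$ times cut this circle into arcs whose lengths $\alpha_1,\dots,\alpha_d$ are uniformly distributed on a simplex. Let $\omega$ record the cyclic order of these $d$ times, the arc containing each of the other $l$ times, and its relative position in that arc. In these coordinates $d\tau$ has density $\prod\alpha_i^{l_i}$, where $l_i$ of the other times lie in the $i$th arc.

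Let $p_i$ and $v_i$ be the mean and the variance of $P$ on the $i$th arc. They do not depend on $\alpha$, and they are polynomials in $(\xi,\zeta)$. At $\zeta=0$ we have $v_i=0$, and the $p_i$ are the vertices of a segment or triangle with sides $\xi_j$. Use $p = \sum\alpha_ip_i$ as a coordinate on the convex hull $\Pi$ of the $p_i$. Completing the square,
\[
v = \sum\alpha_i(|p_i|^2+v_i) - |p|^2 = s_\omega - |p-p_\omega|^2
\]
with $p_\omega$ in the affine span of $\Pi$. At $\zeta=0$ this vanishes at the vertices, so $p_\omega$ is the circumcenter and $s_\omega=\rho^2$. Thus for small $\zeta$ the point $p_\omega$ is interior to $\Pi$. On $\D\Pi$ we have $v = \Oh(|\zeta|^2)$ if $d=2$, and $v \le \max|\xi_j|^2/4 + \Oh(|\zeta|)$ if $d=3$. In both cases $v<c$ on $\D \Pi$, and hence outside $\Pi$. So we may integrate over the whole affine span:
\[
m_{d,l} = \int\frac1{|\Pi|}\int_{\R^{d-1}}G^{(d+l-2)}(s_\omega-|u|^2)\prod_i\alpha_i(p_\omega+u)^{l_i}\,du\,d\omega.
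\]
The product is a polynomial in $u$ of degree at most $l$. Its spherical average is a combination of the $|u|^{2k}$ with $2k \le l$. Integrating by parts $k$ times in $|u|$ turns the corresponding term into a multiple of $\Phi^{(l-k)}(s_\omega)$. At $\zeta=0$ the products integrate over $\omega$ to $(\sum\alpha_i)^l=1$, which gives the second formula.
\end{proof}

We write the resulting forms with $l=0$ as
\[
L_d(\Phi;f_1,\dots,f_d) = \int_{\Gamma_d}\frac{\Phi(\rho(\xi)^2)}{\area(\xi)}\hat f_1(\xi_1)\cdots\hat f_d(\xi_d)\,d\xi.
\]

We now describe the perturbations. Let $J_a \subset (1-\kappa,1+\kappa)$ be finitely many disjoint closed intervals. The \textit{window} of an unordered triple $\{a,a',a''\}$, repetitions allowed, is the set of values of $\rho^2$ on triangles with side lengths in $J_a$, $J_{a'}$, $J_{a''}$. We require different triples to have disjoint windows. This can be arranged for any finite index set. Indeed, the circumradii of the triangles with sides $r_a,r_{a'},r_{a''}$ are analytic functions of the vector $(r_a)_a$, and their gradients at $(1,\dots,1)$ are distinct for distinct triples. So their values are distinct for almost every nearby $(r_a)_a$, and we take small intervals around such $r_a$. By \eqref{e:rho} all windows lie in $(0.326,\infty)$.

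Put
\[
\eps = N^{-K}, \qquad \delta = \frac1{4n}.
\]
Let $q = \sum q_a$, where the $q_a$ are real functions depending on $N$, with $\|q_a\| \le C$, and $\hat q_a$ is supported where $|\xi|$ lies in a fixed compact subset of the interior of $J_a$. Suppose that $V_N$ is real and
\begin{equation}\label{e:vn}
V_N(x) = V_0(x) + \eps N^2q(Nx) + \Oh_{H^n}(N^{-\infty}), \qquad W \in \K_A, \qquad Z_W = Z_{V_N}.
\end{equation}
From now on $N$ is large, and constants are independent of $N$ and $W$. Let
\[
W^0 = 1_{\{|D|<N^\delta\}}W, \qquad U_W(x) = N^{-2}W^0(x/N),
\]
and define $U_V$ in the same way from $V_0$. For $U = U_V, U_W$ we have
\begin{equation}\label{e:u}
\|\hat U\|_{L^1} \le CN^{-2}, \qquad \supp\hat U \subset \{|\zeta| \le N^{\delta-1}\}.
\end{equation}
Apply \eqref{e:tail}, with $M$ large, at $\lambda = N^\delta$ and at $\lambda = C_0N$ for a large constant $C_0$. Using also the inequality $\|\hat h\|_{L^1}^2 \le C\|h\|\,\|h\|_{H^n}$, we get
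\[
N^{-2}W(x/N) = U_W + \eps f + r_W, \qquad N^{-2}V_N(x/N) = U_V + \eps q + r_V.
\]
Here $f$ is real, $\|f\| \le C$, $\supp\hat f \subset \{|\xi| \le C_0\}$, and both remainders satisfy $\|r\| + \|\hat r\|_{L^1} \le C\eps^5$. Write $f_J = 1_J(|D|)f$ and $f_a = f_{J_a}$.

Call a family $G = G_N$ \textit{admissible} if it vanishes on $(-\infty,c]$ for a fixed $c>0$ and $\|G^{(j)}\|_{L^\infty} \le C_jN^{2n+5+j}$ for all $j$. With $M=5K$ put
\[
F_d(G;U;h_1,\dots,h_d) = \sum_{l=0}^{M+1-d}\frac1{l!}T_{d+l}(G;h_1,\dots,h_d,U,\dots,U).
\]

\begin{lem}\label{l:inv}
Let $G$ be admissible.

(a) If $\I_2G$ is supported in a fixed compact subset of $(0,\infty)$ which meets $\{r^2/4\colon r \in J_{a'}\}$ only for $a'=a$, then
\[
F_2(G;U_W;f_a) = F_2(G;U_V;q_a) + \Oh(\eps^{1/3}).
\]

(b) If $G$ is supported in a fixed compact subset of $[0.32,\infty)$ which meets no window except that of $\{a,a',a''\}$, then
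\[
F_3(G;U_W;f_a,f_{a'},f_{a''}) = F_3(G;U_V;q_a,q_{a'},q_{a''}) + \Oh(\eps^{1/3}).
\]
\end{lem}

\begin{proof}
If the $\hat h_j$ are supported in a fixed ball, then \eqref{e:basic} and \eqref{e:u} give
\begin{equation}\label{e:fd}
|F_d(G;U;h_1,\dots,h_d)| \le CN^{2n+3+d}\prod\|h_j\|,
\end{equation}
and $N^{2n+7} \le \eps^{-0.01}$. Apply \eqref{e:test} to $G(\cdot/N^2)$, and use the scaling identity
\[
T_m(G(\cdot/N^2);W) = N^{4-n}T_m(G;N^{-2}W(\cdot/N)).
\]
After scaling the error is $\Oh(\eps^4)$. Expand by multilinearity. Terms containing a remainder $r$ are $\Oh(\eps^4)$. The other terms vanish by \eqref{e:poly} unless they contain at least two factors $f$ or $q$. Terms with four or more such factors are bounded by \eqref{e:fd}. Dividing by $\eps^2/2$,
\begin{equation}\label{e:master}
F_2(G;U_W;f) + \frac\eps3F_3(G;U_W;f) = F_2(G;U_V;q) + \frac\eps3F_3(G;U_V;q) + \Oh(\eps^{1.99}).
\end{equation}

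We first show that $f$ is small away from the intervals $J_a$. Let $J \subset (0,\infty)$ be compact and disjoint from the fixed sets which contain the radial supports of the $\hat q_a$, and let $J'$ be a compact neighborhood of $J$ with the same property. Choose $G$ independent of $N$ so that the function $r \mapsto \I_2G(r^2/4)$ is nonnegative, positive on $J$, and supported in the interior of $J'$. By Lemma \ref{l:mult} and \eqref{e:u},
\begin{equation}\label{e:coerc}
F_2(G;U_V;q) = 0, \qquad \re F_2(G;U_W;f) \ge c\|f_J\|^2 - CN^{-2}\|f_{J'}\|^2
\end{equation}
with $c>0$. So \eqref{e:master} gives $\|f_J\|^2 \le CN^{-2}\|f_{J'}\|^2 + C\eps^{0.99}$. Iterating over $K$ nested sets,
\begin{equation}\label{e:gap}
\|f_J\| \le C\eps^{0.49}.
\end{equation}
Under the hypothesis of (a), Lemma \ref{l:mult} shows that only frequencies in $J_a$ and in one such set $J$ contribute to $F_2$. Thus (a) follows from \eqref{e:fd}, \eqref{e:master} and \eqref{e:gap}.

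For (b) we must exclude a component of $f$ of size $\eps^{1/2}$ whose quadratic term imitates the cubic one. Let $f_* = \sum f_a$. By \eqref{e:gap}, $f = f_{[0,0.1)} + f_* + \Oh_{L^2}(\eps^{0.49})$. If one of three frequencies has length at most $0.1$ and the other two have length at most $1.01$, then \eqref{e:poly} gives $v \le 0.53^2+o(1) < 0.29$. So for admissible $G$ vanishing on $(-\infty,0.29]$,
\begin{equation}\label{e:star}
F_3(G;U_W;f) = F_3(G;U_W;f_*) + \Oh(\eps^{0.48}).
\end{equation}
Let $1.08 \le r' < r \le 1.12$, and choose a fixed nonzero $G \ge 0$ supported in $(r'^2/4,r^2/4)$. This interval lies in $(0.29,0.32)$ and meets no window. By Lemma \ref{l:mult}, both $F_3(G;U_W;f_*)$ and $F_3(G;U_V;q)$ vanish. On the other hand $\I_2G$ is nonnegative, vanishes near $(-\infty,r'^2/4]$, and is positive on all of $[r^2/4,\infty)$. So \eqref{e:coerc} holds with $J = [r,C_0]$ and $J' = [r',C_0]$, and \eqref{e:master} now gives $\|f_J\|^2 \le CN^{-2}\|f_{J'}\|^2 + C\eps^{1.48}$. Iterating,
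\[
\|f_{[1.12,C_0]}\|^2 \le C\eps^{1.48}.
\]
For $G$ as in (b), only frequencies above $1.12$ contribute to $F_2$, by \eqref{e:poly}. Hence $F_2(G;U_W;f) = \Oh(\eps^{1.47})$ and $F_2(G;U_V;q)=0$. Dividing \eqref{e:master} by $\eps$ and using \eqref{e:star} gives $F_3(G;U_W;f_*) = F_3(G;U_V;q) + \Oh(\eps^{0.47})$. By Lemma \ref{l:mult} only the triple $\{a,a',a''\}$ contributes to either side.
\end{proof}

\section{A sharp cubic inequality}\label{s:sharp}

By a \textit{bump} we mean a translate of a dilate of $1_{\{|s|<1\}}\exp(-1/(1-s^2))$. Given bumps $\chi$ and $\theta$, and a small real number $c$, define
\[
w_c(\xi) = |\xi|^{1/2}\chi(|\xi|^2/4+c), \qquad \Lambda_c(u) = L_3(\theta(\cdot+c);w_c(D)u), \qquad S(c) = \sup_{\|u\|=1}\Lambda_c(u),
\]
where $u$ is real. The parameter $c$ will measure the value of the slowly varying part of the potential.

\begin{lem}\label{l:sharp}
Let $|r-1|<\kappa$ and $\sigma=\pm1$. There are bumps $\chi$ and $\theta$, supported arbitrarily near $r^2/4$ and $r^2/3$ respectively, with the following properties.

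(a) $S(0)>0$, the function $S$ is differentiable at $0$, and $\sigma S'(0)>0$.

(b) For every real $u$ with $\|u\|=1$ there is $y \in \R^n$ such that, for all $k$ and all $R \ge 1$,
\[
\int_{|x-y|>R}u^2dx \le C_k\big(S(0) - \Lambda_0(u) + R^{-k}\big).
\]

(c) There is a real $\phi$ with $\|\phi\|=1$ and $\Lambda_0(\phi) = S(0)$, such that $\hat\phi$ is smooth and $w_0\hat\phi>0$ at every point of some sphere centered at $0$.
\end{lem}

The proof of (b) combines Lions' concentration-compactness argument \cite{lions} with a self-improving tail estimate of the kind used by Hundertmark-Lee \cite{hl}.

\begin{proof}
(a) Start with bumps of small radius $\gamma$ centered at $r^2/4$ and $r^2/3$. The multiplier of $\Lambda_c$ is smooth in $(c,\xi)$ and compactly supported in $\xi$, so $S$ is Lipschitz, and $S \ge 0$. At $c=0$ the multiplier is positive on equilateral triangles of side $r$, so $S(0)>0$. Wherever the multiplier is nonzero we have $|\rho^2+c-r^2/3|<\gamma$ and, by \eqref{e:rho}, $|\rho^2 - (r^2-4c)/3| < 4\gamma/3$. These imply $|c|<7\gamma$, so $S(\pm7\gamma)=0$. Therefore there is $c_*\in(-7\gamma,7\gamma)$ at which $S$ is differentiable and $\sigma S'(c_*)>0$. Since $S \ge 0$ we have $S(c_*)>0$. Replace $\chi$ and $\theta$ by $\chi(\cdot+c_*)$ and $\theta(\cdot+c_*)$.

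(b) Write $\Lambda=\Lambda_0$, $S=S(0)$ and $\beta = S-\Lambda(u)$. We may assume $\beta \le S/2$. There is a Schwartz function $k_0$ with
\[
\Lambda(u) = \int k_0(x_1-x_3,x_2-x_3)u(x_1)u(x_2)u(x_3)\,dx.
\]
Divide $\R^n$ into cubes $Q$ of diameter $1$. The integral of the absolute value of the integrand is at most $C\sum_Q\|u\|_{L^2(Q)}^3$, and triples $(x_1,x_2,x_3)$ of diameter at least $R/2$ contribute $\Oh(R^{-k})$. Hence some cube carries a definite fraction of the mass of $u$. Let $y$ be a point of that cube and let $m(R) = \int_{|x-y|>R}u^2$. Then $m(R) \le 1-c_1$ for $R \ge 1$, with $c_1>0$ independent of $u$.

Split $u$ at $|x-y|=R$. A triple of diameter at most $R/2$ which meets both pieces lies in $R/2 \le |x-y| \le 2R$. So
\[
S - \beta \le S(1-m(R))^{3/2} + Sm(R)^{3/2} + C(m(R/2)-m(2R))^{3/2} + C_kR^{-k}.
\]
Since $1-(1-m)^{3/2}-m^{3/2} \ge m(1-\sqrt{1-c_1})$ for $m \le 1-c_1$, this gives
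\begin{equation}\label{e:rec}
m(R) \le C\beta + C(m(R/2)-m(2R))^{3/2} + C_kR^{-k}.
\end{equation}
For one of the radii $R=4^i$, $j \le i<2j$, the difference on the right is at most $1/j$. As $m$ is nonincreasing, $m(R) \le C\beta + o(1)$ as $R \to \infty$, uniformly in $u$. Hence for each $k$ there are $\beta_k>0$ and $R_k$ such that, for $\beta \le \beta_k$ and $R \ge R_k$, \eqref{e:rec} implies
\[
m(R) \le C\beta + C_kR^{-k} + 2^{-k-1}m(R/2).
\]
Iteration proves (b) for $\beta \le \beta_k$. For $\beta>\beta_k$ it is trivial.

(c) Translate a maximizing sequence so that $y=0$, and pass to a weak limit $\phi$. The form $\Lambda$ is weakly sequentially continuous on functions supported in a fixed ball, because its kernel is square integrable there. By (b) the tails are uniformly small, so $\Lambda(\phi)=S$ and $\|\phi\|=1$. The multiplier $m_0$ of $\Lambda$ is nonnegative, so we may replace $\hat\phi$ by the even function $|\hat\phi|$. By (b) this new maximizer decays rapidly in $L^2$, so $\hat\phi$ is smooth. The Euler-Lagrange equation is
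\[
S\hat\phi(\xi_3) = \int m_0(\xi)\hat\phi(\xi_1)\hat\phi(\xi_2)\,d\xi_1, \qquad \xi_2=-\xi_1-\xi_3.
\]
Choose $\xi^0 \in \Gamma_3$ and $r_0>0$ so that $\hat\phi>0$ on the three balls $B(\xi_j^0,r_0)$, and $m_0(\xi)>0$ whenever $|\xi_j-\xi_j^0|<2r_0$ for all $j$. For $|\zeta|<2r_0$, the triangle $(\xi^0_1-\zeta/2,\xi^0_2-\zeta/2,\xi^0_3+\zeta)$ shows that $\hat\phi(\xi_3^0+\zeta)>0$. By symmetry $\hat\phi>0$ on all three balls $B(\xi_j^0,2r_0)$.

Since $m_0$ is rotation invariant, the same argument applies to any $O \in SO(n)$ for which $\hat\phi>0$ on the three balls $B(O\xi_j^0,r_0)$. The set of such $O$ therefore contains a neighborhood of fixed size of each of its points, and so it is all of $SO(n)$. Thus $w_0\hat\phi>0$ on the sphere $|\xi| = |\xi_1^0|$.
\end{proof}

\section{Recovery of values and distances}\label{s:rec}

We now prove Lemma \ref{l:key}. We need some facts about the circumradius. Varying one $\xi_j$ on $\Gamma_3$ with another held fixed amounts to moving one vertex of the triangle, and $\nabla\rho$ denotes any such gradient.

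\begin{lem}\label{l:geom}
If $\kappa$ is small, the following hold on $\T$. First, $|\nabla\rho| = 1/3+\Oh(\kappa)$. Second, for fixed $\xi_3$ the map $\xi_1 \mapsto \nabla_{\xi_1}\rho$ is injective, with invertible differential. Third, $\det\D_{\xi_2}\D_{\xi_3}\rho \ne 0$ in the coordinates $(\xi_2,\xi_3)$.
\end{lem}

\begin{proof}
Let $e_1,e_2,e_3$ be unit vectors in a plane, each obtained from the previous one by a rotation through $2\pi/3$, and let $e_j^\perp$ be $e_j$ rotated through $\pi/2$. Write the vertices as $(3^{-1/2}+a_j)e_j + b_je_j^\perp + c_j$, with $c_j$ normal to the plane. If the $c_j$ vanish, the circumcenter $o$ satisfies
\[
\rho = 3^{-1/2} + a_j - o\cdot e_j + \tfrac{\sqrt3}2(b_j - o\cdot e_j^\perp)^2
\]
up to third order terms, so $o = \frac23\sum a_je_j$ to first order. The $c_j$ lengthen the sides by $|c_i-c_j|^2/2$ to second order. Averaging over $j$, with indices taken mod $3$, we find that up to third order terms
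\[
\rho = \frac1{\sqrt3} + \frac13\sum_j a_j + \frac1{2\sqrt3}\sum_j\Big(b_j - \frac{a_{j+1}-a_{j-1}}{\sqrt3}\Big)^2 + \frac1{6\sqrt3}\sum_{i<j}|c_i-c_j|^2.
\]
So the gradient in the first vertex is $e_1/3$, and the Hessian in that vertex is positive definite. The mixed Hessian in the first two vertices is the invertible matrix
\[
\frac1{\sqrt3}\begin{pmatrix}-1/3 & 1/\sqrt3 & 0\\ -1/\sqrt3 & 0 & 0\\ 0&0&-I_{n-2}/3\end{pmatrix}.
\]
An equilateral triangle is determined by $e_1$ and the opposite side. This proves the lemma for $\kappa=0$. It follows for small $\kappa$ by compactness and the inverse function theorem.
\end{proof}

Fix $C_1=C_1(n)$ so that the ratio of any two values of $|\nabla\rho|$ on $\T$ is within $C_1\kappa$ of $1$.

\subsection*{Construction of $V_N$}
Let $C_*$ be a constant in the interpolation inequality
\begin{equation}\label{e:interp}
\sup|\nabla h| \le C_*\big(\sup|h| + \sup|\nabla^{2n}h|\big)
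\end{equation}
on the unit ball. Choose finitely many distinct points $z_j$ in the open unit ball, one of them $0$, and give each a sign, so that every point of the ball is within $1/(4C_*)$ of a $z_j$ of each sign. Put $\ell = N^{1/n-1}$.

The \textit{sites} $x_a$, with signs $\sigma_a$, are the probes together with the points $X_i + \ell z_j$ for each anchor $X_i$. The latter form the \textit{cluster} of $X_i$. A \textit{short link} is a pair $(a,a')$ of distinct sites in the same cluster. A \textit{long link} is a pair with $x_a = X_j$ and $x_{a'} = X_i$, where $(i,j)$ is linked. Take $\kappa$ small, as specified below. Then choose intervals $J_a$ and $J_e$ as in \S\ref{s:inv}, one for each site $a$ and one for each link $e$.

For a site $a$, apply Lemma \ref{l:sharp} with $r$ the midpoint of $J_a$ and $\sigma=\sigma_a$. Take the bumps so narrow that $w_0$ is supported where $|\xi|$ is interior to $J_a$, and $\supp\theta \subset (0.32,\infty)$ meets no window except that of $\{a,a,a\}$. We suppress the dependence of $\chi,\theta,w_c,\Lambda_c,S,\phi$ on $a$, and set
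\[
q_a(x) = (w_0(D)\phi)(x-Nx_a).
\]

For a link $e = (a,a')$ write $N(x_a-x_{a'}) = R\nu$, where $\nu$ is a unit vector independent of $N$. The number $R$ is a constant times $N^{1/n}$ for a short link, and a constant times $N$ for a long one. Choose $\xi^0 \in \T$ with $\xi^0_1$ and $\xi^0_2$ on the spheres given by Lemma \ref{l:sharp}(c) for $a$ and $a'$, and with $|\xi^0_3|$ interior to $J_e$. After a rotation, $t\nabla_{\xi_1}\rho(\xi^0) = \nu$ for some $t>0$, the gradient being taken with $\xi_3$ fixed. Then
\begin{equation}\label{e:t}
\big|\,t|\nabla\rho| - 1\big| \le C_1\kappa \quad\textrm{on } \T.
\end{equation}
For an amplitude $B$ define
\[
I(B;h_1,h_2,h_3) = \int_{\Gamma_3}e^{iRt\rho(\xi)}B(\xi)\,\hat h_1(\xi_1)\hat h_2(\xi_2)\hat h_3(\xi_3)\,d\xi.
\]
Let $\chi_e \ge 0$ be a smooth radial cutoff, positive at $\xi_3^0$ and supported where $|\xi|$ is interior to $J_e$. Then $I(1/\area;q_a,q_{a'},\chi_e(D)h) = \int\Psi h\,dx$, where
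\[
\hat\Psi(-\xi_3) = \chi_e(\xi_3)\int e^{iRt\rho}\,\area^{-1}\,\hat q_a(\xi_1)\hat q_{a'}(-\xi_1-\xi_3)\,d\xi_1.
\]
Up to a factor of modulus one, this integral has phase $R(t\rho - \nu\cdot\xi_1)$ and a smooth amplitude independent of $N$. By Lemma \ref{l:geom}, for $\xi_3$ near $\xi_3^0$ the phase has exactly one critical point. It is nondegenerate and the amplitude is positive there. Stationary phase gives $\|\Psi\| \ge cR^{-n/2}$ with $c>0$. Let $h$ be whichever of $\re\Psi$ and $\im\Psi$ has the larger norm, and set $q_e = \chi_e(D)h/\|h\|$. Then $q_e$ is real, $\|q_e\| \le C$, and
\begin{equation}\label{e:signal}
|I(1/\area;q_a,q_{a'},q_e)| \ge cR^{-n/2}/2.
\end{equation}

In the integral for $\chi_e(D)\Psi(x)$, the phase depends on $\xi_3$ through $Rt\rho + (Nx_{a'}-x)\cdot\xi_3$. By \eqref{e:t} and integration by parts, $q_e$ and its derivatives are $\Oh(|x-Nx_{a'}|^{-\infty})$ for $|x-Nx_{a'}| \ge (1+2C_1\kappa)R$. We take $\kappa$ so small that $(1+2C_1\kappa)|X_i-X_j| < \dist(X_i,\D\Omega)$ for all linked pairs. Let $q$ be the sum of all the $q_a$ and $q_e$. Then for a suitable fixed real cutoff $\chi_\Omega \in C_c^\infty(\Omega)$,
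\[
V_N(x) = V_0(x) + \eps N^2\chi_\Omega(x)q(Nx)
\]
has the form \eqref{e:vn}. All derivatives of $q$ are bounded, so $V_N \to V_0$ in $C^{K-3}$. For the rest of the section $W$ is as in \eqref{e:vn}, and we use the notation of \S\ref{s:inv}. Note that $W^0$ is bounded in $C^{2n}$ and $\sup|W-W^0| \le CN^{-\delta}$.

\subsection*{Values}
Say that $h$ is \textit{localized at $y$} if
\[
|\D_\xi^\alpha(e^{iNy\cdot\xi}\hat h(\xi))| \le C_\alpha N^{\delta(|\alpha|+n/2)} \quad\textrm{for all } \alpha.
\]
Put $\beta_a = N^{2\delta-3}$ if $a$ is a probe, and $\beta_a = N^{-n-2}$ if $a$ belongs to a cluster.

\begin{lem}\label{l:value}
For each site $a$ there are $y_a \in \R^n$ and $\eta_a \ge 0$ such that, with $B_a = B(y_a,2N^{\delta-1})$,
\begin{align}
\eta_a^2 &\le C\big(N^{\delta-2}\sup_{B_a}|W^0 - V_0(x_a)| + \beta_a\big), \label{e:eta}\\
\sigma_a(W^0(y_a) - V_0(x_a)) &\ge -C\big(N^{2\delta-1}\sup_{B_a}|\nabla W^0| + N^\delta\eta_a^2 + N^2\beta_a\big). \label{e:value}
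\end{align}
Moreover $f_a = f_a' + f_a''$, where both terms have Fourier support in $\{|\xi| \in J_a\}$, $f_a'$ is localized at $y_a$, and $\|f_a''\| \le C(\eta_a + N^{-n-2})$.
\end{lem}

\begin{proof}
We use a regularized inverse of $w_c$:
\[
\chi_N = \chi + N^{-n-2}, \qquad \mu_c(\xi) = |\xi|^{-1/2}\chi_N(|\xi|^2/4+c)^{-1}.
\]
A bump satisfies $|\chi^{(j)}| \le C_j\chi|\log\chi|^{2j}$, and therefore
\begin{equation}\label{e:slow}
|\chi_N^{(j)}| \le C_j(\log N)^{2j}\chi_N.
\end{equation}
In particular $\chi_N$ changes by a bounded factor over distances $\Oh((\log N)^{-2})$. Let $\psi$ be a cutoff equal to $1$ near $\{r^2/4\colon r \in J_a\}$ and supported in a small neighborhood of this set. Put $\Phi_2 = \psi\chi_N^{-2}$, $\Phi_3 = \theta$, and $b_0 = N^{-2}V_0(x_a)$. Define $G_d$ by $\I_dG_d = \Phi_d(\cdot-b_0)$. These functions are admissible, and Lemma \ref{l:inv} gives
\begin{equation}\label{e:same}
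F_d(G_d;U_W;f_a) = F_d(G_d;U_V;q_a) + \Oh(\eps^{1/3}), \qquad d=2,3.
\end{equation}

Let $h$ be real with Fourier support in $\{|\xi| \in J_a\}$. For $c = \Oh(N^{-2})$ put $u_c = \mu_c(D)h$, and let $u=u_0$. The norms of $u_c$ and $u$ are comparable, and $h = w_c(D)u_c + N^{-n-2}|D|^{1/2}u_c$. So
\begin{equation}\label{e:model}
L_2(\Phi_2(\cdot+c);h) = \|u_c\|^2, \qquad L_3(\Phi_3(\cdot+c);h) = \Lambda_c(u_c) + \Oh(N^{-n-2}\|u\|^3).
\end{equation}
Let $U$ be $U_V$ or $U_W$. For $y \in \R^n$ and real $b = \Oh(N^{-2})$ put
\[
\varrho = \sup_{|z-Ny| \le 2N^\delta}|U(z)-b|, \qquad \eta^2 = \int_{|x-Ny|>N^\delta}u^2dx.
\]
We claim that
\begin{equation}\label{e:freeze}
|F_d(G_d;U;h) - L_d(\Phi_d(\cdot+b-b_0);h)| \le C\|u\|^{d-2}\big((N^\delta\varrho+\eps)\|u\|^2 + N^{\delta-2}\eta^2\big).
\end{equation}

To prove this, regard $T_{d+l}(G_d;h,\dots,h,U,\dots,U)$ as a form in $u$ and $U$. Its multiplier is $m_{d,l}$ divided by $d$ factors $\mu_0$. We may insert smooth cutoffs which keep the $|\xi_j|$ near $J_a$ and $|\zeta| \le (\log N)^{-2}$. By Lemma \ref{l:mult} and \eqref{e:slow}, each derivative of the resulting multiplier is bounded by a power of $\log N$. So the form equals
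\[
\int k_l(x,z)\,u(x_1)\cdots u(x_d)\,U(z_1)\cdots U(z_l)\,dxdz,
\]
where, for every $k$, the kernel is at most $C_kN^\delta$ times the $(-k)$th power of one plus the diameter of the set of $d+l$ points. Replacing each $U$ by the constant $b$ sets $\zeta=0$ and gives $b^lL_d(\Phi_d^{(l)}(\cdot-b_0);h)$. To estimate the change, use $|\prod U(z_i) - b^l| \le C\sum|U(z_i)-b|$, $|u(x_1)u(x_2)| \le u(x_1)^2+u(x_2)^2$, and $\sup|u| \le C\|u\|$. The change is at most
\[
C_kN^\delta\|u\|^{d-2}\iint u(x)^2\,\langle x-z\rangle^{-k}\,|U(z)-b|\,dzdx.
\]
Since $|U-b| \le CN^{-2}$, for large $k$ this is bounded by the right side of \eqref{e:freeze}. Finally, the sum over $l$ of $b^lL_d(\Phi_d^{(l)}(\cdot-b_0);h)/l!$ is a Taylor polynomial of $L_d(\Phi_d(\cdot+b-b_0);h)$. By \eqref{e:slow} the remainder is $\Oh(\eps\|u\|^d)$. This proves \eqref{e:freeze}.

Apply this first with $U=U_V$, $h=q_a$, $y=x_a$ and $b=b_0$. Here $u$ is a translate of $(\chi/\chi_N)(|D|^2/4)\phi$, so $\|u\| \le 1$, and $\eta = \Oh(N^{-\infty})$ by \eqref{e:slow}. We have $\varrho = \Oh(N^{\delta-3})$ for a probe. For a site in a cluster $\varrho = \Oh(N^{-\infty})$, because $V_0$ vanishes near the anchor. Since $L_3(\theta;q_a) = S(0)$, \eqref{e:same} gives
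\[
F_2(G_2;U_W;f_a) \le 1 + C\beta_a, \qquad F_3(G_3;U_W;f_a) \ge S(0) - C\beta_a.
\]

Now take $U = U_W$ and $h = f_a$. The trivial bounds $\varrho \le CN^{-2}$ and $\eta \le \|u\|$, inserted in \eqref{e:freeze} with $d=2$, show that $\|u\| \le C$. Then for any $y$ and $b$, with $c = b-b_0$, \eqref{e:model} and \eqref{e:freeze} give
\begin{equation}\label{e:near}
\|u_c\|^2 \le 1 + CE, \qquad \Lambda_c(u_c) \ge S(0) - CE, \qquad E = N^\delta\varrho + N^{\delta-2}\eta^2 + \beta_a.
\end{equation}
In particular $u \ne 0$. Let $Ny_a$ be the point assigned to $u/\|u\|$ by Lemma \ref{l:sharp}(b), take $y = y_a$, and let $\eta_a$ be the corresponding $\eta$. With $b=b_0$, that lemma and \eqref{e:near} give $\eta_a^2 \le CE$. Absorbing the term $N^{\delta-2}\eta_a^2$ proves \eqref{e:eta}. With $b = N^{-2}W^0(y_a)$, \eqref{e:near} gives $S(c) \ge S(0) - CE$. By Lemma \ref{l:sharp}(a) this implies $\sigma_ac \ge -CE$, which proves \eqref{e:value}. For the last assertion take $f_a' = w_0(D)(1_{\{|x-Ny_a| \le N^\delta\}}u)$.
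\end{proof}

In particular, for every site,
\begin{equation}\label{e:crude}
\|f_a''\| \le CN^{-3/4}, \qquad \sigma_a(W(y_a) - V_0(x_a)) \ge -o(1).
\end{equation}

\subsection*{Distances}

\begin{lem}\label{l:dist}
Let $e = (a,a')$ be a link, and suppose that $\|f_a''\| \le CR^{-n/2}$. Then for large $N$
\begin{equation}\label{e:dist}
\big||y_a-y_{a'}| - |x_a-x_{a'}|\big| \le 2C_1\kappa|x_a-x_{a'}|.
\end{equation}
\end{lem}

\begin{proof}
Let $G(s) = \pi^{-1}\vartheta(s)e^{iRt\sqrt s}$, where $\vartheta$ is a cutoff equal to $1$ near the window of $\{a,a',e\}$ and supported in a small neighborhood of it. As $R \le CN$, this is admissible, and Lemma \ref{l:inv} gives
\begin{equation}\label{e:same2}
F_3(G;U_W;f_a,f_{a'},f_e) = F_3(G;U_V;q_a,q_{a'},q_e) + \Oh(\eps^{1/3}).
\end{equation}
For $|\zeta_i| \le N^{\delta-1}$, all $\xi$-derivatives of $R(s_\omega(\xi,\zeta)^{1/2} - \rho(\xi))$ are $\Oh(N^\delta)$. So by Lemma \ref{l:mult}, at the relevant frequencies, $m_{3,l} = R^le^{iRt\rho(\xi)}B_l(\xi,\zeta)$ with $B_0 = 1/\area$. After inserting a cutoff we may assume that each $B_l(\cdot,\zeta)$ is supported in $\T$ and satisfies
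\begin{equation}\label{e:amp}
|\D_\xi^\alpha B| \le C_\alpha N^{\delta|\alpha|}.
\end{equation}
The $l$th term of $F_3(G;U;h_1,h_2,h_3)$ is then
\begin{equation}\label{e:lterm}
\frac{R^l}{l!}\int I\big(B_l(\cdot,\zeta);h_1,h_2,e^{ix\cdot\sum\zeta_i}h_3\big)\prod_i\hat U(\zeta_i)\,d\zeta,
\end{equation}
and $R^l\|\hat U\|_{L^1}^l \le CN^{-l}$.

For amplitudes supported in $\T$ and satisfying \eqref{e:amp} we have three estimates.

(i) Always $|I| \le C\|h_1\|\,\|h_2\|\,\|h_3\|$, by the Cauchy-Schwarz inequality.

(ii) If $h_1$ is localized at some point $y$, then $|I| \le CN^{1/2}R^{-n/2}\|h_2\|\,\|h_3\|$, and likewise with $h_1$ and $h_2$ interchanged. To see this, use the coordinates $(\xi_2,\xi_3)$ and absorb $e^{-iNy\cdot\xi_1} = e^{iNy\cdot\xi_2}e^{iNy\cdot\xi_3}$ into $\hat h_2$ and $\hat h_3$. By H\"ormander's theorem (\cite{hor}, see also \cite[Chapter IX, \S1]{stein}), an operator with kernel $e^{iRt\rho}\tilde B$, where $\tilde B \in C_c^\infty(\R^{2n})$ is fixed and the mixed Hessian of $\rho$ is invertible on $\supp \tilde B$, has norm $\Oh(R^{-n/2})$ on $L^2$. Lemma \ref{l:geom} verifies the hypothesis. Expanding a variable amplitude in a Fourier integral shows that the constant is bounded by a multiple of its $C^{n+1}$ norm. In our case that norm is $\Oh(N^{\delta(n+1+n/2)}) = \Oh(N^{1/2})$.

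(iii) If $h_1$ and $h_2$ are localized at $y_a$ and $y_{a'}$, and \eqref{e:dist} fails, then $I = \Oh(N^{-\infty})\|h_3\|$. Indeed, for fixed $\xi_3$ the gradient of the phase is $Rt\nabla_{\xi_1}\rho - N(y_a-y_{a'})$, which has length at least $C_1\kappa R$ by \eqref{e:t}. The higher derivatives of the phase are $\Oh(R)$, so each integration by parts gains a factor $N^\delta/R \le CN^{-3\delta}$.

The function $q_a$ is localized at $x_a$. By (ii) and \eqref{e:lterm}, the terms with $l \ge 1$ on the right of \eqref{e:same2} are $\Oh(N^{-1/2}R^{-n/2})$. By \eqref{e:signal}, the right side has modulus at least $cR^{-n/2}/4$. On the left, decompose $f_a$ and $f_{a'}$ as in Lemma \ref{l:value}. If \eqref{e:dist} fails, then (i)--(iii) and \eqref{e:crude} bound the left side by
\[
\Oh(N^{-\infty}) + CN^{1/2}R^{-n/2}(\|f_a''\| + \|f_{a'}''\|) + C\|f_a''\|\,\|f_{a'}''\| \le CN^{-1/4}R^{-n/2},
\]
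which is a contradiction.
\end{proof}

\subsection*{End of the proof of Lemma \ref{l:key}}
For a short link $R^{-n/2}$ is a constant times $N^{-1/2}$, so Lemma \ref{l:dist} applies by \eqref{e:crude}. To treat the long links we must improve \eqref{e:crude} at the anchors, and this is the purpose of the clusters.

Fix a cluster. All its pairs satisfy \eqref{e:dist}. A finite configuration is determined up to isometry by its mutual distances. So by compactness, if $\kappa$ is small enough (depending only on the $z_j$), the points $y_a/\ell$ are as close as we please to an isometric copy of the $z_j$. Hence there is a ball $B$ of radius $\ell$ which contains the balls $B_a$ of this cluster, and each point of $B$ is within $\ell/(2C_*)$ of a $y_a$ of each sign. Let $m = \sup_B|W^0|$. Since $\ell^{2n} \le N^{-n}$, rescaling \eqref{e:interp} gives
\begin{equation}\label{e:grad}
\ell\sup_B|\nabla W^0| \le C_*m + CN^{-n}.
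\end{equation}
In the cluster $V_0(x_a)=0$ and $\beta_a = N^{-n-2}$. Insert \eqref{e:grad} and \eqref{e:eta} into \eqref{e:value}, and note that $N^{2\delta-1}/\ell = N^{-2\delta}$. This gives
\[
\sigma_aW^0(y_a) \ge -C(N^{-2\delta}m + N^{-n}).
\]
Now compare the value of $W^0$ at any point of $B$ with its values at nearby points $y_a$ of both signs, using \eqref{e:grad} again. We obtain
\[
m \le \tfrac12m + C(N^{-2\delta}m + N^{-n}),
\]
so $m \le CN^{-n}$. By \eqref{e:eta}, $\|f_a''\| \le CN^{-n/2}$ for every site of the cluster.

Lemma \ref{l:dist} therefore applies to the long links too. Let $Y_i = y_a$, where $a$ is the site with $x_a = X_i$. If $2C_1\kappa\operatorname{diam}\Omega \le \gamma$, then \eqref{e:dist} gives \eqref{e:dis}, and \eqref{e:crude} gives \eqref{e:val} for large $N$. \qed

\section{The heat trace formula}\label{s:trace}

It remains to derive \eqref{e:heat} and to relate $Z_V$ to the resonances. For real Schwartz $V$ the difference of the heat operators is trace class, and its trace is the integral of its kernel over the diagonal (see e.g.\ \cite{bs}). Let $B_\tau$ be the standard Brownian bridge in $\R^n$ on $[0,1]$. By the Feynman-Kac formula the trace is
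\[
(4\pi z)^{-n/2}\int\mathbb E\Big[\exp\Big(-z\int_0^1V(x+\sqrt{2z}B_\tau)\,d\tau\Big) - 1\Big]dx.
\]
Expand the exponential. The integral of the $m$th term is at most $z^m\|V\|_{L^1}\|V\|_{L^\infty}^{m-1}/m!$ in modulus. Write each factor $V$ as a Fourier integral, so that integration in $x$ restricts the frequencies to $\Gamma_m$. There $\sum\xi_j\cdot B_{\tau_j} = -\int_0^1P\cdot dB$ is a centered Gaussian variable with variance $v(\xi,\tau)$. Hence
\[
\mathbb E\exp\Big(i\sqrt{2z}\sum_j\xi_j\cdot B_{\tau_j}\Big) = e^{-zv(\xi,\tau)},
\]
which proves \eqref{e:heat}.

The last lemma collects known results.

\begin{lem}\label{l:res}
Let $V \in C_c^\infty(\R^n;\R)$, and let $W \in L^\infty(\R^n;\R)$ have compact support. Suppose that they have the same resonances and, if $n \ge 3$, that $0$ is not one of them. Then $W$ is smooth and $Z_W = Z_V$.
\end{lem}

\begin{proof}
If two real bounded compactly supported potentials have the same resonances and one is smooth, then so is the other. This is proved in \cite{sz} for $n$ odd and in \cite[Theorem 1.5]{chr} for $n$ even. The additional hypothesis made there for $n=4$ holds when $0$ is not a resonance.

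Let $\mathsf S_V(\lambda)$ be the scattering matrix and let $E_k$ be the negative eigenvalues. The Birman-Krein formula (see \cite[\S3.9]{dz} and \cite[\S2]{chr}) reads
\[
\Tr(e^{z(\Delta-V)} - e^{z\Delta}) = \frac1{2\pi i}\int_0^\infty e^{-z\lambda^2}\D_\lambda\log\det\mathsf S_V(\lambda)\,d\lambda + \sum_ke^{-zE_k} + c_V,
\]
where the constant $c_V$ vanishes if $0$ is not a resonance. The $E_k$ are the same for $V$ and $W$. We claim that the two traces differ by a constant multiple of $z^{1-n/2}$.

If $n$ is even, equality of the resonances implies $\det\mathsf S_V = \det\mathsf S_W$, by \cite[Theorem 1.4 and \S3]{chr}. So the traces agree if $n \ge 4$, and differ by a constant if $n=2$.

If $n$ is odd, the factorization of the scattering determinant over the resonances (\cite{z97}, \cite[\S3.10]{dz}) shows that $p(\lambda) = \D_\lambda\log(\det\mathsf S_V/\det\mathsf S_W)$ is a polynomial. Since $0$ is not a resonance, each scattering matrix is $I$ plus $\lambda^{n-2}$ times a trace class family holomorphic near $0$ (see \cite[\S3.7]{dz}). So $p(\lambda) = \Oh(\lambda^{n-3})$ as $\lambda \to 0$. By \eqref{e:heat} both traces are $\Oh(z^{1-n/2})$ as $z \to 0$, so $p$ has degree at most $n-3$. Thus $p$ is a multiple of $\lambda^{n-3}$, and the claim follows.

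By the claim and \eqref{e:heat}, $z(Z_V(z) - Z_W(z))$ is constant for $z>0$. Letting $z \to 0$ shows that the constant is zero. By analytic continuation and continuity, $Z_V = Z_W$ on $\re z \ge 0$.
\end{proof}

\end{document}
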